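\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cJ{\mathcal{J}}
\def\cO{\mathcal{O}}
\def\cT{\mathcal{T}}
\def\cU{\mathcal{U}}
\def\cW{\mathcal{W}}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\FEmb}{FEmb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Diff}{Diff}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

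\begin{document}

\title{Homology of spaces of algebraic embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Segal's theorem on spaces of holomorphic maps to embeddings. For a smooth projective $n$-fold and $r\geq 2n+1$, the space of algebraic embeddings in $\PP^r$ has the integral homology of the space of formal embeddings, in a range that grows linearly with the degree. In particular, for $r\geq 3$ the Hilbert scheme of smooth curves in $\PP^r$ has, in such a range, the homology of the space of all symplectic surfaces of the same degree and genus.
\end{abstract}
\maketitle

\section*{Introduction}

Let $X$ be a smooth connected complex projective variety of dimension $n\geq 1$, and let $\alpha\in H^2(X,\ZZ)$ be the class of a line bundle. Among the holomorphic maps $f:X\to\PP^r$ with $c_1(f^*\cO(1))=\alpha$, the embeddings form an open subset $\Emb_\alpha(X,\PP^r)$. When $X$ is a curve, varying its complex structure and forgetting the parametrization leads to the Hilbert scheme $H_{d,g,r}$ of smooth connected curves of degree $d$ and genus $g$ in $\PP^r$.

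Segal \cite{segal} proved that the holomorphic maps from a curve to $\PP^r$ have the same homology as the continuous maps, in a range growing with the degree. This was extended to $X=\PP^n$ by Mostovoy \cite{mostovoy} and to arbitrary $X$ by Aumonier \cite{aumonier2}. There are similar results for sections subject to a condition on the jet at each point, such as the equations of smooth hypersurfaces (\cite{tommasi}, \cite{aumonier1}). Injectivity is not a condition of this kind: it involves pairs of points, and its failures at different pairs are not independent. The theorems on maps determine the homology of $\Emb_\alpha(X,\PP^r)$ only in degrees up to $2(r-2n)-2$, where the non-embeddings can be ignored. For space curves this leaves only $H_0$. As far as we know, the analogue of Segal's theorem for embeddings has been open even for rational curves in $\PP^3$.

We prove this analogue for all $X$ and all $r\geq 2n+1$, which are the only values of $r$ for which high multiples of an ample class come from embeddings. The role of continuous maps is played by formal embeddings: smooth embeddings together with a deformation of the differential to a complex linear injection. Theorem \ref{main} compares the two spaces in integral homology, and also in homotopy when $r\geq 2n+2$.

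For curves, Gromov's $h$-principle puts the result in a geometric form. By Theorem \ref{hilb}, for $r\geq 3$ the inclusion of $H_{d,g,r}$ in the space of symplectic surfaces of degree $d$ and genus $g$ in $\PP^r$ is an isomorphism on $H_i(-,\ZZ)$ for
$$i\leq (2r-5)\left\lfloor \frac{d-2g+1}{16}\right\rfloor-2 .$$
We have not tried to optimize the constant $16$. These are comparison theorems, and the groups themselves do depend on $d$ (Example \ref{ex}).

The proof belongs to the circle of ideas of Vassiliev's resolutions of discriminants \cite{vassiliev1}, which he applied to real polynomial knots in \cite{vassiliev2}. We pass from holomorphic to smooth sections through finite dimensional spaces, as in \cite{mostovoy} and \cite{aumonier1}. An embedding is then tested on finite subsets of $X$, as in the calculus of embeddings; the number $2r-4n-1$ below is the one that governs convergence in Weiss's work \cite{weiss} on the homology of spaces of smooth embeddings. We parametrize the finite subsets by a symmetric power of the cone on $X$. This takes care of colliding points and of the dependence among double points at the same time.

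\section{Definition of formal embeddings}

Throughout, $r\geq 2n+1$ and
$$c:=2r-4n\geq 2 .$$
Homology has integral coefficients. Dimensions and codimensions are real unless otherwise stated, and spaces of smooth maps carry the $C^\infty$ topology.

\begin{definition}
A \emph{formal embedding} of $X$ in $\PP^r$ is a pair $(f,G)$, where $f:X\to\PP^r$ is a smooth embedding and $G=(G_t)_{0\leq t\leq 1}$ is a continuous path of smooth, fibrewise injective, $\RR$-linear bundle maps $TX\to f^*T\PP^r$, such that $G_0=df$ and $G_1$ is $\CC$-linear. Those with $c_1(f^*\cO(1))=\alpha$ form a space $\FEmb_\alpha(X,\PP^r)$.
\end{definition}

Constant paths define an inclusion $\Emb_\alpha(X,\PP^r)\to\FEmb_\alpha(X,\PP^r)$.

\begin{definition}
A holomorphic line bundle $L$ on $X$ is \emph{$M$-separating} if the restriction
$$H^0(X,L)\to\bigoplus_{x\in S}L\otimes\cO_X/\mathfrak m_x^2$$
is surjective for every subset $S\subset X$ with $|S|\leq M$.
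\end{definition}

On a curve of genus $g$, any line bundle of degree at least $2M+2g-1$ is $M$-separating. In general, the $(2M-1)$-st power of a very ample bundle is $M$-separating: multiply an arbitrary linear form by the squares of $M-1$ linear forms, each vanishing at exactly one of the given points. For the same reason, real polynomials of degree at most $2M-1$ take arbitrary $1$-jets at any $M$ points of a Euclidean space.

\subsection{}
Fix an $M$-separating line bundle $L$ with $M\geq 2$ and $c_1(L)=\alpha$. It is very ample. Put $A:=L^{\oplus (r+1)}$, and let $\nabla$ be the Chern connection of a Fubini--Study metric. Where a smooth section $s$ of $A$ does not vanish, it defines a map $f=[s]$ to $\PP^r$ and an identification $A/\CC s\cong f^*T\PP^r$. Under this identification $\nabla s$ induces $df$.

\begin{notation}
Let $\cW$ be the real Fr\'echet space of pairs $w=(s,F)$, where $s$ is a smooth section of $A$ and $F=(F_t)_{0\leq t\leq 1}$ is a continuous path of smooth $\RR$-linear bundle maps $TX\to A$, such that $F_0=\nabla s$ and $F_1$ is $\CC$-linear. The holomorphic sections, with constant paths, form a subspace $W_0\cong H^0(X,A)$.
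\end{notation}

\begin{definition}
A point $x\in X$ is \emph{regular} for $w=(s,F)$ if $s(x)\neq 0$ and the map $\overline F_t:T_xX\to A_x/\CC s(x)$ induced by $F_t$ is injective for all $t\in[0,1]$. Otherwise $x$ is \emph{singular}. A subset $S\subset X$ is \emph{good} for $w$ if all its points are regular and $f=[s]$ is injective on $S$.
\end{definition}

Let $\cU\subset\cW$ be the open set of those $w$ for which $X$ is good. For a subspace $W\subset\cW$ and a finite set $S\subset X$ we write
$$U(W):=\cU\cap W,\qquad E_S(W):=\{w\in W\,:\,S\text{ is good for }w\}.$$
Thus $U(W_0)$ consists of the holomorphic sections which define embeddings.

Let $P$ be the space of pairs $(s,G)$, where $s$ is a nowhere vanishing smooth section of $A$ and $([s],G)$ is a formal embedding. It depends only on the smooth bundle underlying $L$, and it is a principal bundle over $\FEmb_\alpha(X,\PP^r)$ for the group $\cG:=C^\infty(X,\CC^*)$. The map
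\begin{equation}\label{UP}
\cU\to P,\qquad (s,F)\mapsto (s,\overline F),
\end{equation}
is a homotopy equivalence. Indeed, its fibres are convex, and it has a section: lift $G_t$ to the orthogonal complement of $s$, and add $1-t$ times the component of $\nabla s$ along $s$.

\begin{notation}
For $N\geq 0$ and $x\in X$, let $D^N_x$ be the real vector space of pairs $(v,Q)$, where $v\in A_x$ and $Q(t)$ is a polynomial of degree at most $N$ with coefficients in $\Hom_\RR(T_xX,A_x)$, such that $Q(1)$ is $\CC$-linear.
\end{notation}

\begin{definition}
A finite dimensional real subspace $W\subset\cW$ is \emph{admissible of order $N$} if
\begin{enumerate}
\item its elements are semialgebraic, and their paths $F_t$ are polynomials in $t$ of degree at most $N$;
\item the evaluation map $W\to\prod_{x\in S}D^N_x$ is surjective whenever $|S|\leq M$.
\end{enumerate}
\end{definition}

Since $D^0_x$ is the space of holomorphic $1$-jets of $A$ at $x$, the space $W_0$ is admissible of order $0$.

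\begin{lemma}\label{exhaust}
There is an increasing sequence of admissible subspaces $W_N\supset W_0$ of order $N$, for $N\geq 2M$, such that $\varinjlim U(W_N)\to\cU$ is a weak homotopy equivalence.
\end{lemma}

\begin{proof}
Embed $X$ in a Euclidean space by real algebraic functions $y_1,\dots,y_a$. Let $\Pi_N$ be the space of real polynomials of degree at most $N$ in these functions. Let $W_N$ be spanned by $W_0$ and by the pairs $(s,F)$ with
$$F_t=(1-t)\nabla s+t\,\varphi^{1,0}+\sum_{l=1}^{N-1}t^{l}(1-t)\,\varphi_l .$$
Here $s$ lies in the span of $\Pi_N\cdot H^0(X,A)$, the bundle maps $\varphi$ and $\varphi_l$ lie in the span of the spaces $\Pi_N\,dy_h\otimes H^0(X,A)$, and $\varphi^{1,0}$ is the $\CC$-linear part of $\varphi$.

In affine charts these data are real rational functions. The holomorphic sections span each fibre of $A$ over $\RR$, the $dy_h$ span each cotangent space, and $\Pi_N$ takes arbitrary $1$-jets at $M$ points. Hence $s$, $\nabla s$, $\varphi$ and the $\varphi_l$ can be prescribed independently at $M$ points, and $W_N$ is admissible.

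By the Weierstrass theorem, $\bigcup_N W_N$ is dense in $\cW$. An open subset of a locally convex space is weakly equivalent to the direct limit of its intersections with an increasing sequence of finite dimensional subspaces with dense union \cite{palais}.
\end{proof}

\begin{lemma}\label{finite}
If $|S|\leq M$, the inclusion $E_S(W_0)\to E_S(W_N)$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
Whether $S$ is good for $w\in W_N$ depends only on the image of $w$ in $\prod_{x\in S}D_x^N$. So $E_S(W_N)$ is the preimage of an open set $O^N\subset\prod_{x\in S}D^N_x$ under a linear surjection, and is homotopy equivalent to $O^N$. The same holds for $N=0$. Finally, $O^N$ deformation retracts onto $O^0$ by the homotopy
$$(v,Q(t))\mapsto\big(v,Q(\tau+(1-\tau)t)\big),\qquad 0\leq\tau\leq1,$$
applied at each point of $S$.
\end{proof}

\section{Structure of embedding spaces}

By Lemma \ref{finite}, small finite subsets of $X$ do not distinguish holomorphic sections from formal ones. We will show that these subsets determine the homology of $U(W)$ in low degrees. Let $W$ be an admissible subspace, of any order $N$.

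\begin{definition}
A \emph{defect} of $w\in W$ is a minimal subset of $X$ which is not good for $w$. It is either a singular point, or a pair of regular points with the same image under $f$. A \emph{cluster} is a nonempty finite union of defects.

A cluster $S$ consists of $a\geq 0$ singular points and of some regular points, which $f$ partitions into groups of sizes $m_1,\dots,m_b\geq 2$. Its \emph{rank} is
$$\nu(S):=a+\sum_{i=1}^b(m_i-1).$$
Let $\nu(w)\in\{0,1,\dots,\infty\}$ be the supremum of the ranks of the clusters of $w$, with $\nu(w)=0$ for $w\in U(W)$.
\end{definition}

We note three properties of the rank.
\begin{itemize}
\item $|S|\leq 2\nu(S)$.
\item If $S\subsetneq S'$ are clusters, then $\nu(S)<\nu(S')$.
\item A cluster of rank $h\geq 2$ contains one of rank $h-1$. To obtain it, remove a singular point, or one point from a group of size at least $3$, or a whole group of size $2$.
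\end{itemize}

\begin{lemma}\label{codim}
For $1\leq h\leq M/2$, the closure $\Delta_h$ of the set $\{w\in W:\nu(w)\geq h\}$ is semialgebraic, of codimension at least $ch$ in $W$.
\end{lemma}

\begin{proof}
We first check that the data for which $x$ is singular have codimension at least $2r-2n$ in $D^N_x$. The condition $v=0$ has codimension $2r+2$. Now fix $v\neq0$. If $N=0$ or $t=1$, then $Q(t)$ induces an arbitrary $\CC$-linear map $\CC^n\to\CC^r$, and non-injectivity has codimension $2(r-n+1)$. If $N\geq 1$ and $t<1$, then $Q(t)$ induces an arbitrary $\RR$-linear map, and non-injectivity has codimension $2r-2n+1$. Letting $t$ vary lowers the latter by at most one.

If $\nu(w)\geq h$, then $w$ has a cluster $S$ of rank exactly $h$, and $|S|\leq 2h\leq M$. This is a semialgebraic condition on $w$, and there are finitely many possible types $(a;m_1,\dots,m_b)$. Fix a type, a set $S$ and its partition. By admissibility, the corresponding $w$ have codimension at least
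$$a(2r-2n)+2r\sum_i(m_i-1)$$
in $W$. The set $S$ varies in a family of dimension $2n(a+\sum_i m_i)$. Since $m_i\leq 2(m_i-1)$, the difference of these two numbers is at least $(2r-4n)h$. Passing to the closure does not change the dimension of a semialgebraic set.
\end{proof}

From now on we fix an integer $j\geq1$ and take
$$M=4(n+1)j,\qquad k=2j-2,\qquad q=(c-1)j .$$

\begin{notation}
Let $CX=X\times[0,1]/X\times\{0\}$ be the cone on $X$, and identify $X$ with the closed subset $X\times\{1\}$. Put
$$R:=\Sym^k(CX).$$
This is a compact contractible semialgebraic set of dimension $(2n+1)k\leq(4n+2)j$. For $\rho\in R$, let $S(\rho)$ be the intersection of the support of $\rho$ with $X$. Define
$$\cE(W):=\{(\rho,w)\in R\times W\,:\,S(\rho)\text{ is good for }w\}.$$
The fibre of $\cE(W)$ over $\rho\in R$ is $E_{S(\rho)}(W)$. Its fibre over $w\in W$ will be denoted by $R_w$.
\end{notation}

\begin{lemma}\label{fibres}
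(i) The set $\cE(W)$ is open in $R\times W$.

(ii) If $w\notin U(W)$ and $H^i_c(R_w)\neq 0$, then $\nu(w)\geq\max(i,j)$ and $i\leq(4n+2)j$.
\end{lemma}

\begin{proof}
(i) Let $(\rho_l,w_l)\to(\rho,w)$, and suppose that $S(\rho_l)$ contains a defect $\{x_l,y_l\}$ of $w_l$, where $x_l=y_l$ is allowed. After passing to a subsequence, $x_l\to x$ and $y_l\to y$ with $x,y\in S(\rho)$. Assume that $S(\rho)$ is good for $w$. Regularity is an open condition on the pair consisting of the point and the element of $W$. So for large $l$ the points $x_l$ and $y_l$ are regular, hence distinct, and $f_l(x_l)=f_l(y_l)$. In the limit $f(x)=f(y)$, and therefore $x=y$. But $df$ is injective at $x$, and $f_l\to f$ in the $C^1$ topology near $x$. Thus for large $l$ all the $f_l$ are injective on one fixed neighbourhood of $x$, a contradiction.

(ii) The bound on $i$ follows from the dimension of $R$. For the other bound we may assume that $\nu(w)<\infty$, so that $w$ has finitely many defects. Put $Z=R\setminus R_w$. As $R$ is compact and contractible, $H^i_c(R_w)=\tilde H^{i-1}(Z)$, with the usual convention $\tilde H^{-1}(\emptyset)=\ZZ$.

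For a finite set $S\subset X$, let $Z_S=\{\rho\in R:S\subset S(\rho)\}$. This set is empty if $|S|>k$. Otherwise it is homeomorphic to $\Sym^{k-|S|}(CX)$, which is contractible. Moreover $Z_S\cap Z_{S'}=Z_{S\cup S'}$. So $Z$ is covered by the closed contractible semialgebraic sets $Z_S$, where $S$ runs over the clusters with $|S|\leq k$, and each nonempty intersection of members of this cover is again a member. By the nerve theorem \cite{bjorner}, $Z$ is homotopy equivalent to the order complex of the poset of these clusters.

The rank increases strictly along a chain, so this complex has dimension at most $\nu(w)-1$. This gives $i\leq\nu(w)$. If $\nu(w)<j$, then the union of all defects has at most $2j-2=k$ points. It is then a greatest element of the poset, so $Z$ is contractible and $H_c^*(R_w)=0$.
\end{proof}

We recall how the homology groups of the fibres of a map are assembled into a complex of sheaves (\cite{ks}, Chapters II and III). Let $p:Y\to B$ be a topological submersion of finite dimensional locally compact spaces, that is, a map which locally on $Y$ is a projection $B'\times\RR^e\to B'$. The functor $p^*$ on derived categories has the left adjoint $p_\sharp=Rp_!(-\otimes p^!\ZZ)$, which commutes with base change. Put
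$$\cH(Y):=p_\sharp\ZZ .$$
Its cohomology sheaf $\cH_i(Y)$ in degree $-i$ has stalk $H_i(Y_b)$ at $b\in B$. By adjunction, a map $Y\to Y'$ of submersions over $B$ induces a morphism $\cH(Y)\to\cH(Y')$, which on stalks is the usual map in homology. If the fibres are oriented, then $\cH(Y)=Rp_!\ZZ[e]$, and an open inclusion induces extension by zero.

We apply this to the open subsets $R\times U(W)\subset\cE(W)$ of $R\times W$, viewed over $R$. Since $R$ is contractible, $H^{-i}(R,\cH(R\times U(W)))=H_i(U(W))$. We obtain a homomorphism
\begin{equation}\label{approx}
H_i(U(W))\to H^{-i}\big(R,\cH(\cE(W))\big),
\end{equation}
which is natural for inclusions of admissible subspaces.

\begin{proposition}\label{conv}
The homomorphism \eqref{approx} is an isomorphism for $i\leq q-2$.
\end{proposition}

\begin{proof}
Let $e=\dim W$ and $\cE'=\cE(W)\setminus(R\times U(W))$. Since $R$ is compact, \eqref{approx} is the middle arrow in the exact sequence
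$$H_c^{e-i-1}(\cE')\to H_c^{e-i}(R\times U(W))\to H^{e-i}_c(\cE(W))\to H_c^{e-i}(\cE').$$
It is therefore enough to prove the following.

\begin{claim}
$H_c^m(\cE')=0$ for $m>e-q$.
\end{claim}

Consider the projection $\pi:\cE'\to W\setminus U(W)$ and the spectral sequence
$$H^a_c\big(W\setminus U(W),R^l\pi_!\ZZ\big)\Rightarrow H_c^{a+l}(\cE').$$
The stalk of $R^l\pi_!\ZZ$ at $w$ is $H^l_c(R_w)$. By Lemma \ref{fibres}, this sheaf vanishes for $l>(4n+2)j$. For the other values of $l$ it is supported on $\Delta_h$, where
$$h=\min\big(\max(l,j),\,M/2\big).$$
By Lemma \ref{codim}, a nonzero term of the spectral sequence has $a\leq\dim\Delta_h\leq e-ch$. It remains to check that $ch-l\geq q$.
\begin{itemize}
\item If $l\leq j$, then $ch-l\geq cj-j=q$.
\item If $j\leq l\leq M/2$, then $ch-l=(c-1)l\geq q$.
\item If $M/2\leq l\leq(4n+2)j$, then
$$ch-l\geq 2c(n+1)j-(4n+2)j=cj+(c-2)(2n+1)j\geq q .$$
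\end{itemize}
This proves the claim and the proposition.
\end{proof}

\begin{corollary}\label{fixedL}
If $L$ is $4(n+1)j$-separating, the natural map $U(W_0)\to P$ is an isomorphism on $H_i$ for $i\leq q-2$.
\end{corollary}

\begin{proof}
For each $\rho\in R$ we have $|S(\rho)|\leq k\leq M$. By Lemma \ref{finite}, the morphism $\cH(\cE(W_0))\to\cH(\cE(W_N))$ is an isomorphism on all stalks, hence an isomorphism. Apply Proposition \ref{conv} to both $W_0$ and $W_N$. It follows that $H_i(U(W_0))\to H_i(U(W_N))$ is an isomorphism for $i\leq q-2$. Now let $N\to\infty$, and use Lemma \ref{exhaust} and the equivalence \eqref{UP}.
\end{proof}

The spaces $U(W_0)$ need not form a fibre bundle as $L$ varies. The first part of the next lemma makes up for this.

\begin{lemma}\label{family}
(i) Let $Y\to B$ be a submersion of smooth manifolds with $B$ contractible, and let $\phi:Y\to T$ be a continuous map to any space. If each restriction $Y_b\to T$ is an isomorphism on $H_i$ for $i\leq m$, then so is $\phi$.

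(ii) Let $K\to K'$ be a homomorphism of topological groups which is a weak homotopy equivalence. Let $Y\to Y'$ be an equivariant map from a principal $K$-bundle to a principal $K'$-bundle. If it is an isomorphism on $H_i$ for $i\leq m$, then so is $Y/K\to Y'/K'$.
\end{lemma}

\begin{proof}
(i) Any class in $H_i(Y_b)$ comes from a relatively compact open set $O\subset Y_b$. Over a small ball $B'$ around $b$, the inclusion of $O$ extends to an open embedding $B'\times O\to Y$. So each germ of a section of $\cH_i(Y)$ is obtained by transporting a cycle to the nearby fibres, and its image in $H_i(T)$ is locally constant. Hence $\phi$ defines a morphism from $\cH_i(Y)$ to the constant sheaf $H_i(T)$. By assumption this is an isomorphism for $i\leq m$.

Poincar\'e duality on $Y$ gives a first quadrant spectral sequence
$$E^2_{a,i}=H_c^{\dim B-a}(B,\cH_i(Y))\Rightarrow H_{a+i}(Y).$$
For $i\leq m$ we have $E^2_{a,i}=H_a(B,H_i(T))$, which vanishes unless $a=0$. Thus $H_i(Y_b)\to H_i(Y)$ is an isomorphism for $i\leq m$, and (i) follows.

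(ii) There is a map between the homotopy fibre sequences $Y\to Y/K\to BK$ and $Y'\to Y'/K'\to BK'$. The induced map of Serre spectral sequences is an isomorphism on the rows $0,\dots,m$ of the second page, and hence on the abutment in degrees at most $m$.
\end{proof}

\begin{theorem}\label{main}
Let $X$ be a smooth connected complex projective variety of dimension $n$, and let $r\geq 2n+1$ and $j\geq 1$. Let $\alpha\in H^2(X,\ZZ)$ be the class of a holomorphic line bundle. Assume that all holomorphic line bundles of class $\alpha$ are $4(n+1)j$-separating, and that their spaces of sections have the same dimension. Then the inclusion
$$\Emb_\alpha(X,\PP^r)\to\FEmb_\alpha(X,\PP^r)$$
induces an isomorphism on $H_i(-,\ZZ)$ for $i\leq(2r-4n-1)j-2$. If $r\geq 2n+2$, this map is moreover $\big((2r-4n-1)j-2\big)$-connected.
\end{theorem}

\begin{proof}
Fix $L$ of class $\alpha$, and let $B$ be the vector space of antiholomorphic $1$-forms on $X$. For $b\in B$, the operator $\bar\partial+b$ defines a holomorphic structure $L_b$ on the smooth bundle $L$. The map $b\mapsto L_b$ is the universal covering of $\Pic^\alpha(X)$. By Grauert's theorem, the spaces $H^0(X,L_b)^{\oplus(r+1)}$ form a vector bundle over $B$.

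Let $Y$ be the open subset of this bundle consisting of the pairs $(b,s)$ for which $s$ vanishes nowhere and defines an embedding. The space $P$ does not depend on $b$, so there is a continuous map $Y\to P$. Corollary \ref{fixedL} applies to each fibre of the submersion $Y\to B$. By Lemma \ref{family}(i), the map $Y\to P$ is an isomorphism on $H_i$ for $i\leq q-2$.

Let $\Gamma\subset\cG$ be the subgroup of those $\gamma$ for which $\gamma^{-1}\bar\partial\gamma\in B$. It acts on $Y$ by
$$\gamma\cdot(b,s)=(b-\gamma^{-1}\bar\partial\gamma,\ \gamma s),$$
and $Y$ is a principal $\Gamma$-bundle over $\Emb_\alpha(X,\PP^r)$. By Hodge theory, each component of $\cG$ contains an element of $\Gamma$, unique up to a constant factor. The identity component $C^\infty(X,\CC)/2\pi i\ZZ$ of $\cG$ deformation retracts onto the constants. Hence $\Gamma\to\cG$ is a weak homotopy equivalence. The map $Y\to P$ is equivariant, and Lemma \ref{family}(ii) gives the first statement.

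If $r\geq 2n+2$, then $c\geq4$. By Lemma \ref{codim}, the complement of $U(W)$ in any admissible $W$ has codimension at least $4$. So $Y$ and all the $U(W_N)$ are simply connected. By Lemma \ref{exhaust}, so is $P$. By Whitehead's theorem $Y\to P$ is $(q-2)$-connected, and the same then holds for the map of quotients.
\end{proof}

\begin{remark}
Let $H$ be very ample and $\alpha=d\,c_1(H)$. There is a $d_0$ such that all line bundles of class $d'c_1(H)$ with $d'\geq d_0$ are globally generated and have no higher cohomology. The product of a globally generated bundle with $H^{2M-1}$ is $M$-separating. So for large $d$, Theorem \ref{main} applies with $j=\lfloor(d-d_0)/(8n+8)\rfloor$.

For $r\leq 2n$ and large $d$ there are no embeddings of class $\alpha$. Indeed, in $\PP^{2n}$ the self-intersection $d^{2n}(H^n)^2$ of the image would equal the top Chern number of the normal bundle, which is $O(d^n)$.
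\end{remark}

\section{Curves in $\PP^r$}

We now take $n=1$ and $r\geq3$, and allow the complex structure of the curve to vary.

\begin{notation}
Let $\Sigma$ be a closed connected oriented surface of genus $g$, and let $\omega$ be the Fubini--Study form for which a line has area $1$. Let $\tilde S$ be the space of smooth embeddings $f:\Sigma\to\PP^r$ of degree $d$ with $f^*\omega>0$. The space of symplectic surfaces of degree $d$ and genus $g$ is
$$S_{d,g,r}:=\tilde S/\Diff^+(\Sigma),$$
and $\tilde S$ is a principal bundle over it (\cite{km}, Section 44). Complex curves are symplectic, so there is an inclusion $H_{d,g,r}\to S_{d,g,r}$. Let $\tilde H\to H_{d,g,r}$ be the pullback of $\tilde S$.

Let $T$ be the space of pairs $(f,G)$, where $f:\Sigma\to\PP^r$ is a smooth embedding of degree $d$ and $G$ is a path of fibrewise injective bundle maps $T\Sigma\to f^*T\PP^r$ with $G_0=df$ and $G_1^*\omega>0$.
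\end{notation}

\begin{lemma}\label{gromov}
(i) The map $\tilde S\to T$ given by constant paths is a weak homotopy equivalence.

(ii) For any complex curve $C$ with underlying oriented surface $\Sigma$, the inclusion $\FEmb_d(C,\PP^r)\to T$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
A deformation retraction of the space of permitted endpoints $G_1$, keeping $f$ fixed, induces a homotopy equivalence of the spaces of pairs $(f,G)$, by concatenation of paths.

For (ii), write $G_1=G'+G''$ as the sum of its $\CC$-linear and antilinear parts. The condition $G_1^*\omega>0$ means that $|G'|>|G''|$ at each point. It is preserved when $G''$ is shrunk to $0$.

For (i), fix an area form $\sigma$ on $\Sigma$ of total area $d$. Let $\tilde S_\sigma\subset\tilde S$ and $T_\sigma\subset T$ be defined by the conditions $f^*\omega=\sigma$ and $G_1^*\omega=\sigma$, respectively. The first inclusion is an equivalence by Moser's isotopy argument, and the second by rescaling $G_1$.

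Gromov's $h$-principle for isosymplectic embeddings applies to closed manifolds in codimension at least $4$ (\cite{gromov}, 3.4.2; \cite{em}, Section 12.1). In its parametric form, it says that the isosymplectic embeddings are weakly equivalent to the smooth embeddings which preserve the class of the symplectic form and are equipped with a homotopy of the differential, through injective bundle maps, to an isosymplectic one. Our codimension is $2r-2\geq4$, so $\tilde S_\sigma\to T_\sigma$ is a weak equivalence.
\end{proof}

\begin{theorem}\label{hilb}
Let $r\geq 3$, $g\geq0$, $j\geq 1$ and $d\geq 16j+2g-1$. The inclusion
$$H_{d,g,r}\to S_{d,g,r}$$
induces an isomorphism on $H_i(-,\ZZ)$ for $i\leq(2r-5)j-2$.
\end{theorem}

\begin{proof}
Put $m=(2r-5)j-2$. By Lemma \ref{family}(ii) for the group $\Diff^+(\Sigma)$, together with Lemma \ref{gromov}(i), it is enough to show that $\tilde H\to T$ is an isomorphism on $H_i$ for $i\leq m$.

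Choose three, one or no points on $\Sigma$, according as $g=0$, $g=1$ or $g\geq 2$. Let $\cD$ be the group of diffeomorphisms of $\Sigma$ which fix these points and are homotopic to the identity. Let $\cJ$ be the space of complex structures on $\Sigma$ compatible with the orientation. By the theorem of Earle and Eells \cite{ee}, the group $\cD$ is contractible, and $\cJ$ is a principal $\cD$-bundle over the Teichm\"uller space $\cT$, which is a contractible complex manifold.

A smooth trivialization of the universal curve $(C_t)_{t\in\cT}$, compatible with the markings, gives a section of this bundle. The map $\tilde H\to\cJ$ is $\cD$-equivariant. Therefore
$$\tilde H\cong\cD\times Y,\qquad\text{where }\ Y=\{(t,f)\,:\,t\in\cT,\ f\in\Emb_d(C_t,\PP^r)\}.$$
In particular, $Y\to\tilde H$ is a homotopy equivalence.

Every line bundle of degree $d$ on $C_t$ is nonspecial and $8j$-separating. By the Euler sequence, $H^1(C_t,f^*T\PP^r)=0$ for all $(t,f)\in Y$. So $Y$ is a manifold and $Y\to\cT$ is a submersion. On the fibre over $t$, the map $Y\to T$ factors as
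$$\Emb_d(C_t,\PP^r)\to\FEmb_d(C_t,\PP^r)\to T .$$
By Theorem \ref{main} and Lemma \ref{gromov}(ii), this composition is an isomorphism on $H_i$ for $i\leq m$. Lemma \ref{family}(i) concludes the proof.
\end{proof}

Theorem \ref{main} and Lemma \ref{gromov}(ii) also show that, in the same range, the homology of $\Emb_d(C,\PP^r)$ is the same for all curves $C$ of genus $g$. It does vary with $d$, as the first nontrivial case shows.

\begin{example}\label{ex}
Let $C=\PP^1$, $r=3$ and $d\geq 7$. Then $\Emb_d(\PP^1,\PP^3)$ is the complement of a discriminant $\Delta\subset\PP^{4d+3}$. Let $L^{[2]}$ be the rank two bundle on $\Sym^2\PP^1=\PP^2$ whose fibre at a divisor $z$ is $H^0(\cO(d)|_z)$. The set $\Delta$ is the image of the locus $I\subset\PP^2\times\PP^{4d+3}$ where the evaluation map
$$\cO^{\oplus4}\to L^{[2]}\boxtimes\cO(1)$$
is not surjective. The locus $I$ is reduced and irreducible, of complex codimension $3$.

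Since $\cO(d)$ is $4$-separating, the dimension count in the proof of Lemma \ref{codim} shows that a general point of $I$ has a single defect, which is a pair of distinct points. So $I\to\Delta$ is birational, and $\Delta$ is an irreducible hypersurface. If $\zeta$ is the class of a line in $\PP^2$, then $c(L^{[2]})=(1-\zeta)^{1-d}$. The Porteous formula gives
$$\deg\Delta=4\big(c_1^2-c_2\big)(L^{[2]})=4\binom{d-1}{2}.$$
Hence
$$H_1\big(\Emb_d(\PP^1,\PP^3)\big)\cong\ZZ/2(d-1)(d-2).$$
For $d\geq47$ we may take $j=3$ in Theorem \ref{main}. By Lemma \ref{gromov}, this cyclic group is then also the first homology of the space of symplectic embeddings $S^2\to\PP^3$ of degree $d$.
\end{example}

\begin{thebibliography}{99}

\bibitem{aumonier1} A.~Aumonier, \emph{An $h$-principle for complements of discriminants}, preprint, 2021.

\bibitem{aumonier2} A.~Aumonier, \emph{The topology of spaces of holomorphic maps to projective space}, preprint, 2024.

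\bibitem{bjorner} A.~Bj\"orner, \emph{Topological methods}, in: Handbook of Combinatorics, Elsevier, 1995, 1819--1872.

\bibitem{ee} C.~J.~Earle and J.~Eells, \emph{A fibre bundle description of Teichm\"uller theory}, J. Differential Geom. \textbf{3} (1969), 19--43.

\bibitem{em} Y.~Eliashberg and N.~Mishachev, \emph{Introduction to the $h$-principle}, Graduate Studies in Mathematics 48, Amer. Math. Soc., 2002.

\bibitem{gromov} M.~Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem{ks} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem{km} A.~Kriegl and P.~W.~Michor, \emph{The convenient setting of global analysis}, Amer. Math. Soc., 1997.

\bibitem{mostovoy} J.~Mostovoy, \emph{Spaces of rational maps and the Stone--Weierstrass theorem}, Topology \textbf{45} (2006), 281--293; and \emph{Truncated simplicial resolutions and spaces of rational maps}, Q. J. Math. \textbf{63} (2012), 181--187.

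\bibitem{palais} R.~S.~Palais, \emph{Homotopy theory of infinite dimensional manifolds}, Topology \textbf{5} (1966), 1--16.

\bibitem{segal} G.~Segal, \emph{The topology of spaces of rational functions}, Acta Math. \textbf{143} (1979), 39--72.

\bibitem{tommasi} O.~Tommasi, \emph{Stable cohomology of spaces of non-singular hypersurfaces}, Adv. Math. \textbf{265} (2014), 428--440.

\bibitem{vassiliev1} V.~A.~Vassiliev, \emph{Complements of discriminants of smooth maps: topology and applications}, Amer. Math. Soc., 1992.

\bibitem{vassiliev2} V.~A.~Vassiliev, \emph{On spaces of polynomial knots}, Sb. Math. \textbf{187} (1996), 193--213.

\bibitem{weiss} M.~Weiss, \emph{Homology of spaces of smooth embeddings}, Q. J. Math. \textbf{55} (2004), 499--504.

\end{thebibliography}

\end{document}
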